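\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Renormalized mobility and dynamic exponents of\\ fractional stochastic Ginzburg-Landau equations\\ at and below the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We study stationary lattice approximations of the cubic stochastic Ginzburg-Landau equation with a fractional Laplacian of order $\alpha$ in $d\le3$ space dimensions, at a small but fixed coupling constant. In the critical dimension $d=2\alpha$ they converge to an Ornstein-Uhlenbeck process, with time slowed down by a factor strictly between zero and one. For small $\eps=2\alpha-d>0$ the autocorrelation time grows like the correlation length to the power $\alpha+\eps^{2+o(1)}$. The dynamic exponent is thus anomalous, and the anomaly has the order predicted by the $\eps$-expansion.
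\end{abstract}

\section{Introduction}

This article has a static part (Section~\ref{sec:static}), which follows the Gibbs measure of the SPDE
\begin{equation}\label{eq:spde}
dX_t=\big[-(-\Delta)^{\alpha/2}X_t-gX_t^3+CX_t\big]\,dt+\sqrt2\,dW_t
\end{equation}
from small to large scales, and a dynamic part (Section~\ref{sec:dynamic}), which draws conclusions for the SPDE itself. Here $W$ is a cylindrical Wiener process over the $d$-dimensional torus, $g>0$, and $C$ is a renormalization constant. For $\alpha=2$, E, Jentzen \& Shen~\cite{EJS} showed that the convolutional Wick cube of the linear solution exists precisely when $d<4$. For general $\alpha$ the same power counting gives the condition
\[
\eps:=2\alpha-d>0 .
\]
In this subcritical regime the small scale theory is now well developed; see Hairer~\cite{Hairer} and, for the fractional equation, Duch, Gubinelli \& Rinaldi~\cite{DGR}. That theory leaves two questions open. The first is what becomes of \eqref{eq:spde} at $\eps=0$. The second is how \eqref{eq:spde} behaves for $\eps>0$ on large scales near its phase transition, where the Wilson-Fisher fixed point is expected to govern it. We address both questions for $d\in\{1,2,3\}$, small $\eps$ and small $g$.

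To be precise, let $\Lambda=(\Z/N\Z)^d$, let $A$ be the power of order $\alpha/2$ of the negative lattice Laplacian, let $\nu\in\R$, and consider the stationary solution of
\begin{equation}\label{eq:sde}
d\phi_x=\big[-(A\phi)_x-g\phi_x^3-\nu\phi_x\big]\,dt+\sqrt2\,dB_x,\qquad x\in\Lambda ,
\end{equation}
with independent standard Brownian motions $B_x$. With $\Phi=\sum_x\phi_x$, the susceptibility, the correlation length and the autocorrelation time are
\begin{equation}\label{eq:defs}
\chi=N^{-d}\,\E[\Phi^2],\qquad \xi=\chi^{1/\alpha},\qquad
\cT=\int_0^\infty\frac{\E[\Phi(0)\Phi(t)]}{\E[\Phi^2]}\,dt .
\end{equation}
For the linear equation, $\cT=\chi=\xi^\alpha$.

\emph{In the case $\eps=0$} the field $X^N_t(x/N)=N^{(d-\alpha)/2}\phi_x(N^\alpha t)$ solves the discretization of \eqref{eq:spde} with mesh $1/N$, with $C=-N^\alpha\nu$ and with the same coupling constant $g$ for all $N$. Theorem~\ref{thm:critical} in Subsection~\ref{sec:critical} shows that if $N^\alpha/\chi\ge1$ has a finite limit $m$, then $X^N_{t/\sigma_N}$ converges to the stationary solution of
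\begin{equation}\label{eq:OU}
dV_t=-\big[(-\Delta)^{\alpha/2}+m\big]V_t\,dt+\sqrt2\,dW_t .
\end{equation}
The \emph{mobility} $\sigma_N=\chi/\cT$ stays away from both $0$ and $1$. The nonlinearity therefore disappears in the limit, but it slows the dynamics down by a finite, nontrivial factor. For $d=3$ this is the case $\alpha=3/2$, the endpoint of the range treated in \cite{DGR}.

\emph{In the case $\eps>0$} the slowing down accumulates over the scales. Theorem~\ref{thm:WF} in Subsection~\ref{sec:WF} shows that for every $\delta\in(0,1)$ and all sufficiently small $\eps$,
\[
c\,\xi^{\alpha+\eps^{2+\delta}}\le\cT\le C\,\xi^{\alpha+\eps^{2-\delta}} .
\]
In this sense the dynamic exponent is $z=\alpha+\eps^{2+o(1)}$, and in particular $z>\alpha$. A correction of order $\eps^2$ was predicted by Halperin, Hohenberg \& Ma~\cite{HHM} for $\alpha=2$; see \cite{Chen} for the long-range computation.

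We briefly compare these results with earlier work. On the static side, Gaussianity in the critical dimension is due to Aizenman \& Duminil-Copin~\cite{ADC} and, for long-range models, to Panis~\cite{Panis}. The long-range Wilson-Fisher fixed point and its static exponents were studied in \cite{BMS,Slade}. On the dynamic side, most results on critical SPDEs let the coupling constant vanish logarithmically \cite{CSZ,CET,GR,DS}. The fixed coupling result \cite{CMT} for the Burgers equation relies on a Gaussian invariant measure. Bauerschmidt \& Bodineau~\cite{BB} determined the spectral gap of the four-dimensional hierarchical model up to logarithms, and Bauerschmidt \& Dagallier~\cite{BD,BD2} bounded log-Sobolev constants in terms of susceptibilities. We know of no earlier identification of the limit of a $\Phi^4$ equation in its critical dimension at fixed coupling, and of no earlier proof of an anomalous dynamic exponent at a Wilson-Fisher fixed point.

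The proofs rest on the fact that the long-range part of $A$ can be removed scale by scale without leaving the class of ferromagnets. Correlation inequalities are then available along the whole renormalization group flow. Shlosman's sign theorem closes the hierarchy of flow equations, and the inequality of Ding, Song \& Sun controls large fields, so that no cluster expansion is needed. Several ingredients come from elsewhere. Tree bounds from flow equations go back to Brydges \& Kennedy~\cite{BK}. The combination of stochastic localization \cite{Eldan,BBD} with the Ding-Song-Sun inequality is from \cite{BD,BD2}. The linear response process of Subsection~\ref{sec:local} is the parallel coupling of Klartag \& Lehec~\cite{KL}. Subsection~\ref{sec:critical} uses the Helffer-Sj\"ostrand representation \cite{HS} in the spirit of \cite{KV,GOS}. The bounds obtained from the worst external field, as in \cite{BD,BD2}, lose a term of first order in the running coupling constant on each scale. The main point here is that the true loss is of second order.

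The results have limits. They do not cover $\alpha=2$, $d=4$, because the Laplacian has no long-range part to remove. We also do not prove that $\sigma_N$ converges, or that $\log\cT/\log\xi$ has a limit when $\eps>0$.

\subsection{Notation}

We write $|x|$ for the distance from $0$ in $\Lambda$, $e_k(x)=e^{ik\cdot x}$ for $k\in\frac{2\pi}N\Z^d\cap[-\pi,\pi]^d$, $\phi(f)=\sum_xf_x\phi_x$, $\Phi_k=\phi(e_k)$ and $(S_x\phi)_y=\phi_{x+y}$. Translation invariant matrices are identified with functions on $\Lambda$, and a hat denotes the Fourier transform. Inequalities between vectors or matrices hold entrywise. A kernel $u(x_1,\dots,x_n)$ is also viewed as a multilinear form, and $\|u\|=\sum_{x_2,\dots,x_n}|u(0,x_2,\dots,x_n)|$. We denote $L^p$-norms of random variables by $\|\cdot\|_p$, and the Lipschitz constant of $F$ in the variable $\phi_x$ by $\Lip_x(F)$. A dot denotes $r\frac{d}{dr}$. The constants $c,C$ and those implicit in $\lesssim$, $\asymp$, $O(\cdot)$ depend only on $d$ and on the exponents of $L^p$-norms, unless stated otherwise.

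\section{Renormalization of the Gibbs measure along ferromagnets}\label{sec:static}

\subsection{Setting and assumptions}\label{sec:setting}

Let $d\in\{1,2,3\}$, $\eps\in[0,\eps_0]$, $\alpha=(d+\eps)/2$ and $g\in(0,g_0]$, where $\eps_0\le1/10$ and $g_0$ are sufficiently small constants depending only on $d$. Let $\mu\propto e^{-H}d\phi$ be the invariant measure of \eqref{eq:sde}, where
\[
H(\phi)=\tfrac12\phi\cdot A\phi+\sum_x\big(\tfrac g4\phi_x^4+\tfrac\nu2\phi_x^2\big).
\]
We assume that $\nu$ is such that $1\le\xi\le N$. With $\Delta$ the lattice Laplacian, define for $r>0$
\[
s_r=\frac{r^{-\alpha}}{\Gamma(1-\alpha/2)},\qquad K_r=\alpha s_r\,e^{r^2\Delta},\qquad R_r=\int_r^\infty K_\rho\frac{d\rho}\rho .
\]
Then $\hat R_r(0)=s_r$, and the subordination formula gives
\[
A+R_r=s_r+\int_0^r\alpha s_\rho\big(1-e^{\rho^2\Delta}\big)\frac{d\rho}\rho .
\]
This matrix has nonpositive off-diagonal entries. Hence the probability measures
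\[
\mu_{r,h}(d\phi)\propto e^{h\cdot\phi-\frac12\phi\cdot R_r\phi}\mu(d\phi),\qquad r\in(0,\infty],\ h\in\R^\Lambda ,
\]
are ferromagnetic. Let $\bar\phi_r(h)$ and $\Sigma_r(h)$ be their mean and covariance. Put $G_r=\Sigma_r(0)$, $\chi_r=\|G_r\|$ and $G=G_\infty$, so that $\chi=\chi_\infty$. For even $n\ge4$ let $u_n$ be $(-1)^{n/2-1}$ times the $n$-point cumulant of $\mu_{r,0}$, and let $v_n=\|u_n\|/\chi_r^n$. The \emph{running coupling constant} is
\[
a_r=r^\eps v_4(r)\quad(1\le r\le\xi),\qquad a_r=a_1\quad(r<1),\qquad a_r=a_\xi\quad(r>\xi).
\]

\subsection{Correlation inequalities}

The following facts are known for ferromagnetic Ising models. They pass to $\phi^4$ measures through the approximation of Simon \& Griffiths~\cite{SG}.

\begin{lem}[Known inequalities]\label{lem:known}
Assume the setting of Subsection~\ref{sec:setting} and let $r\in(0,\infty]$.
\begin{enumerate}
\item[(a)] {\rm(Fortuin, Kasteleyn \& Ginibre~\cite{FKG})} Increasing functions are positively correlated under $\mu_{r,h}$. Consequently $|\Cov(F,F')|\le\sum_{x,y}\Lip_x(F)\Lip_y(F')\Sigma_r(h)_{xy}$.
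\item[(b)] {\rm(Ding, Song \& Sun~\cite{DSS}; see \cite{BD} for $\phi^4$)} $0\le\Sigma_r(h)\le G_r$ for all $h\in\R^\Lambda$. Consequently $|\bar\phi_r(h)-\bar\phi_r(h')|\le G_r|h-h'|$.
\item[(c)] {\rm(Shlosman~\cite{Shlosman}; see also \cite{CJN})} $u_n\ge0$ for all even $n\ge4$.
\item[(d)] {\rm(Lee-Yang theorem, in the form of Newman~\cite{Newman})} If $f\ge0$, then there are numbers $t_i\ge0$ with $u_{2j}(f,\dots,f)=\frac{(2j)!}j\sum_it_i^j$ for all $j\ge2$. Consequently $u_{2j}(f,\dots,f)\le(2j)!\,u_4(f,f,f,f)^{j/2}$.
\item[(e)] {\rm(Griffiths' inequality, see \cite{Ginibre})} $G_r$ is nonincreasing in $\nu$ and in $g$.
\end{enumerate}
\end{lem}

\begin{lem}[Third cumulants in arbitrary fields]\label{lem:third}
For $f\ge0$ and any $h$, the joint cumulant of $\phi_x,\phi(f),\phi(f)$ under $\mu_{r,h}$ is at most $4\,(G_rf)(x)\,G_r(f,f)^{1/2}$ in absolute value.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:third}]
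Let $Y$ be $\phi(f)$ minus its mean and let $t=G_r(f,f)^{-1/2}$. By Lemma~\ref{lem:known}(b), $\E e^{\pm tY}\le e^{1/2}$ and
\[
|\Cov(\phi_x,e^{\pm tY})|=|\bar\phi_r(h\pm tf)_x-\bar\phi_r(h)_x|\,\E e^{\pm tY}\le e^{1/2}t\,(G_rf)(x).
\]
Both functions $2t^{-2}\sinh(tY)\pm Y^2$ are increasing in $\phi$. So Lemma~\ref{lem:known}(a) gives $|\Cov(\phi_x,Y^2)|\le2t^{-2}\Cov(\phi_x,\sinh(tY))$, and the claim follows.
\end{proof}

\subsection{Flow of the coupling constant}

\begin{prop}[Running coupling constant]\label{prop:flow}
Assume the setting of Subsection~\ref{sec:setting}. Then $|\nu|\lesssim1$ and the following hold.
\begin{enumerate}
\item[(a)] For $1\le r\le\xi$ we have $|\dot a|\lesssim(\eps+a)a$ and $a_r\lesssim\eps+(g^{-1}+\log r)^{-1}$. If $\eps>0$, there is $r_0=r_0(d,g,\eps)$ such that $a_r\asymp\eps$ for $r_0\le r\le\xi$.
\item[(b)] $1/\chi_r=1/\chi+s_r(1+O(a_r))$, and in particular $\chi_r\asymp\min(r,\xi)^\alpha$. For $\rho<r\le\infty$,
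\[
\int_\rho^r\alpha s_t\chi_t\frac{dt}t=\log\frac{\chi_r}{\chi_\rho}+O\Big(\int_\rho^ra_t\min\big(1,t^\alpha,(\xi/t)^\alpha\big)\frac{dt}t\Big).
\]
\item[(c)] For $r\le\xi$ we have $\sum_xe^{c|x|/\max(r,1)}G_r(x)\lesssim\chi_r$ and $\big\||x_1-x_2|^2u_4\big\|\lesssim r^2\|u_4\|$.
\item[(d)] $\max_k|\hat G(k)-(\hat A(k)+1/\chi)^{-1}|\lesssim a_\xi\chi$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
\emph{Step 1: flow equations.} Since $\dot R=-K$, the logarithm $F(h)$ of the partition function of $\mu_{r,h}$ satisfies $\dot F=\frac12\operatorname{Tr}K(\nabla^2F+\nabla F\otimes\nabla F)$. Write $[u]=\frac12\sum_{y,z}K(y-z)u(\cdot,y,z)$. Differentiation at $h=0$ gives
\begin{equation}\label{eq:flow}
\dot G_r=G_rKG_r-[u_4],\qquad
\dot u_n=\sum_{i=1}^n(G_rK)_i\,u_n+\sum u_lKu_{l'}-[u_{n+2}] .
\end{equation}
Here $(G_rK)_i$ acts on the $i$-th variable. The second sum runs over the unordered splittings of the $n$ variables into two sets of odd sizes $l-1,l'-1\ge3$. All kernels in \eqref{eq:flow} are nonnegative by Lemma~\ref{lem:known}(c), so the last terms may be dropped in upper bounds. Moreover $\|[u]\|\le\alpha sp_r\|u\|$, where $p_r=e^{r^2\Delta}(0)\lesssim\max(1,\min(r,N))^{-d}$. With $\gamma=\|[u_4]\|/(\alpha s\chi_r^2)\in[0,p_rv_4\chi_r^2]$ we obtain
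\begin{equation}\label{eq:ode}
\begin{gathered}
(1/\chi_r)^{\textstyle\cdot}=-\alpha s(1-\gamma),\qquad
\dot v_4=4\gamma\alpha s\chi_rv_4-\chi_r^{-4}\|[u_6]\|,\\
\dot v_6\le6\gamma\alpha s\chi_rv_6+10\alpha s\chi_r^2v_4^2,\qquad
\dot v_8\le8\gamma\alpha s\chi_rv_8+56\alpha s\chi_r^2v_4v_6 .
\end{gathered}
\end{equation}
As $r\to0$ the mass $s_r$ diverges, and Laplace's method gives $s_r\chi_r\to1$, $v_4\to6g$, $v_6\to0$ and $v_8\to0$.

In Steps 2--5 we assume, for a small constant $a_*$, that
\begin{equation}\label{eq:hyp}
s_r\chi_r\le2\quad\text{and}\quad a_r\le a_*\qquad\text{for all }r .
\end{equation}

\emph{Step 2: sizes.} By \eqref{eq:ode}, $1/\chi_r\le1/\chi+s_r$, so $\chi_r\asymp\min(r,\xi)^\alpha$. On $(0,1]$ we have $\gamma\lesssim v_4r^{2\alpha}$ and $s\chi_r^2\lesssim r^\alpha$. Gronwall's lemma therefore gives $v_4\asymp g$, $v_6\lesssim g^2$ and $v_8\lesssim g^3$ there. On $[1,\xi]$ put $b_6=v_6/(r^\alpha v_4^2)$ and $b_8=v_8/(r^{2\alpha}v_4^3)$. Then $\gamma\lesssim a$, $|\dot v_4|\lesssim a(1+b_6)v_4$, and
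\[
\dot b_6\le\big(-\alpha+Ca(1+b_6)\big)b_6+C,\qquad \dot b_8\le\big(-2\alpha+Ca(1+b_6)\big)b_8+Cb_6 .
\]
For small $a_*$ this yields
\begin{equation}\label{eq:sizes}
v_6\lesssim r^\alpha v_4^2,\qquad v_8\lesssim r^{2\alpha}v_4^3,\qquad |\dot v_4|\lesssim av_4\qquad(1\le r\le\xi).
\end{equation}
On $[\xi,\infty)$ the function $s\chi_r$ has bounded integral against $dr/r$. So $\|u_4\|$ grows by a bounded factor there, and $\gamma\lesssim a_\xi$. Altogether $\gamma\lesssim a_r\min(1,r^{2\alpha})$. Since $a_r$ varies at most like a small power of $r$, integrating the first equation of \eqref{eq:ode} gives (b). In particular $\alpha s\chi_r\le\alpha(1+Ca_*)$.

\emph{Step 3: moments.} Fix $r\le\xi$, a coordinate $i$ and $0<\vartheta\le c_0/\max(r,1)$. For $\rho\le r$ let $X=\sum_x(\cosh(\vartheta|x_i|)-1)G_\rho(x)$. All kernels are even, so \eqref{eq:flow} gives
\[
\dot X\le\alpha s\,e^{C\vartheta^2\rho^2}(\chi_\rho+X)^2-\alpha s\chi_\rho^2 .
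\]
The quantity $Y=X/(\chi_\rho\vartheta^2\rho^2)$ stays bounded by a constant as $\rho\to0$, because $G_\rho\le(A+R_\rho+\nu)^{-1}$ for small $\rho$ by Lemma~\ref{lem:known}(e). It satisfies
\[
\dot Y\le\big(\alpha s\chi_\rho(1+\gamma)-2\big)Y+C+Cc_0^2(Y+Y^2).
\]
Since $\alpha\le1.55$, we get $Y\lesssim1$ for small $c_0$. This proves the first bound in (c), and letting $\vartheta\to0$ shows that $\sum_x|x|^2G_r(x)\lesssim r^2\chi_r$. Next, \eqref{eq:flow} shows that the ratio $W=\||x_1-x_2|^2u_4\|/\|u_4\|$ satisfies $\dot W\le Ca\min(1,r^\alpha)W+Cr^2$. As $W\to0$ for $r\to0$, the second bound in (c) follows.

\emph{Step 4: the two-point function.} Let $E_r=(\hat A+\hat R_r+1/\chi)^{-1}$, so that $\dot E=\hat KE^2$. The difference $\mathcal E=\hat G_r-E_r$ solves
\[
\dot{\mathcal E}=\hat K(\hat G_r+E_r)\,\mathcal E-\widehat{[u_4]} .
\]
By (b), $|\mathcal E(0)|\lesssim a_r\chi_r$. For $r\le\xi$, Step 3 shows that $\mathcal E(k)-\mathcal E(0)$ solves a linear equation with coefficient at most $2\alpha(1+Ca_*)$ and with source $O(a_rr^{\alpha+2}|k|^2)$, and that it is $O(r^{\alpha+2})$ as $r\to0$. Since $2\alpha<\alpha+2$, it is $O(a_r\chi_rr^2|k|^2)$. This bounds $\mathcal E(k)$ up to the scale $\min(\xi,1/|k|)$. Beyond that scale $\hat K(k)\chi_r$ has bounded integral against $dr/r$, and the source is $O(a_rs_r\chi_r^2)$. Hence
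\begin{equation}\label{eq:twopoint}
\max_k|\hat G_r(k)-E_r(k)|\lesssim a_r\chi_r\qquad(1\le r\le\infty),
\end{equation}
which contains (d).

\emph{Step 5: the sign of the one-loop term.} Let $1\ll M\ll L$ be constants, $L\le r\le\xi$, $v=v_4(r)$ and $|k|\le M/r$. In this step implicit constants marked by $M$ may depend on $M$. For $\rho\in[r/L,r]$ write $E=E_\rho(k)$ and $E_0=E_\rho(0)$. Both are of order $\rho^\alpha$. Define
\[
y(k)=\frac{\hat u_4(k,-k,0,0)}{E^2E_0^2},\qquad z(k)=\frac{\hat u_6(k,-k,0,0,0,0)}{E^2E_0^4}.
\]
Of the ten splittings in the equation for $u_6$, four keep the momenta $k$ and $-k$ together and six separate them. So \eqref{eq:flow}, \eqref{eq:sizes} and \eqref{eq:twopoint} give
\[
\dot y=O_M(av),\qquad \dot z=4\dot E_0\,y(0)y(k)+6\dot E\,y(k)^2+O_M(a\rho^\alpha v^2).
\]
At $\rho=r/L$ we have $y=v\,(1+O_M(L^{-2}+a\log L))$ by (c), and $z=O_M(L^{-\alpha}r^\alpha v^2)$ by \eqref{eq:sizes}. With $\iota=L^{-\alpha}+a\log L$ it follows that, at $\rho=r$,
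\[
y=v\,(1+O_M(\iota)),\qquad z=v^2(4E_0+6E)+O_M(\iota\,r^\alpha v^2).
\]
The second equation of \eqref{eq:ode} can be written as
\[
\dot v_4=\frac1{2N^d}\sum_k\hat K(k)\Big[\frac{4v}{\chi_r}\hat u_4(k,-k,0,0)-\frac1{\chi_r^4}\hat u_6(k,-k,0,0,0,0)\Big].
\]
The bracket is $O(v^2r^{3\alpha})$ for all $k$, and it equals $-6v^2E^3+O_M(\iota\,v^2r^{3\alpha})$ for $|k|\le M/r$. Furthermore $N^{-d}\sum_{|k|\le M/r}\hat KE^3\asymp r^\eps$ uniformly in $M\ge1$, and the remaining momenta contribute $O(e^{-cM^2}v^2r^\eps)$. Choosing first $M$, then $L$ and then $a_*$, we conclude that
\[
\dot a=\eps a-\beta a^2\quad\text{with}\quad c\le\beta\le C\qquad(L\le r\le\xi).
\]
This is a linear equation for $1/a$. Since $a\asymp g$ on $[1,L]$, it gives (a).

\emph{Step 6: removal of \eqref{eq:hyp}.} For small $g_0,\eps_0$, statements (a) and (b) improve \eqref{eq:hyp} to $s_r\chi_r\le3/2$ and $a_r\le a_*/2$. Both $\sup_rs_r\chi_r$ and $\sup_ra_r$ are continuous in $\nu$, and $\chi$ is monotone in $\nu$. So it suffices to check \eqref{eq:hyp} at the value $\nu_1$ for which $\chi=1$. Integration by parts and $u_4\ge0$ give
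\[
1\le(\nu+s_r+3g\chi_r)\chi_r .
\]
For $r=\infty$ this shows that $\nu_1\ge0$. The Brascamp-Lieb inequality then gives $\chi_r\le1/(s_r+\nu_1)$, so $\nu_1\le1$ and $s_r\chi_r\le1$, and Step 2 gives $a_1\asymp g$. Thus \eqref{eq:hyp} holds for all admissible $\nu$. Finally, the last display with $r=1$ shows that $\nu\ge-C$.
\end{proof}

\subsection{Covariances in external fields}

For $1\le r\le\xi$ put $\ell=\log(1/a_r)$ and $\eta_r=r^{-(d+\alpha)/2}$, so that $\chi_r\eta_r^2r^d\asymp1$. For a field $h$ define its local size and the relative loss of susceptibility by
\[
Z_r(x;h)=1+\max_y\frac{|h_y|/\eta_r}{1+|x-y|/r},\qquad
D_r(x;h)=1-\frac1{\chi_r}\sum_y\Sigma_r(h)_{xy}\in[0,1].
\]
Let $B$ be the ball of radius $C_1\ell r$ around $x$. By Proposition~\ref{prop:flow}(c) we can fix $C_1$ so large that $\sum_{y\notin B}(1+|x-y|/r)G_r(x-y)\lesssim a_r^{10}\chi_r$. Define the quadratic form
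\[
Q_r(x;h)=\frac1{2\chi_r}\,u_4(\delta_x,1_B,h1_B,h1_B).
\]

\begin{lem}[Loss of susceptibility]\label{lem:deficit}
Assume the setting of Subsection~\ref{sec:setting}, let $1\le r\le\xi$ and write $Z=Z_r(x;h)$. Then for all $h,h'\in\R^\Lambda$,
\begin{align}
|D_r(x;h)-D_r(x;h')|&\lesssim a_r^{10}+\ell^C\Big(\frac{(G_r|h-h'|)(x)}{\chi_r\eta_r}\Big)^{1/2},\label{eq:cont}\\
|D_r(x;h)-Q_r(x;h)|&\lesssim a_r^{3/2}\ell^CZ^6,\qquad D_r(x;h)\lesssim a_r\ell^CZ^6 .\label{eq:deficit}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:deficit}]
Let $e=\eta_r1_B$ and $\Psi(t)=\bar\phi_r(h+te)_x-\bar\phi_r(h'+te)_x$. Lemma~\ref{lem:known}(b) gives $|\Psi|\le(G_r|h-h'|)(x)$, and Lemma~\ref{lem:third} gives $|\Psi''|\lesssim\chi_r\eta_r\ell^{d/2}$. Now \eqref{eq:cont} follows from $|\Psi'(0)|^2\le4\sup|\Psi|\sup|\Psi''|$ and the choice of $B$.

Since $\|u_4\|\eta_r^2/\chi_r\asymp a_r$, we have $|Q_r|\lesssim a_r\ell^2Z^2$. So the second bound in \eqref{eq:deficit} follows from the first. Let
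\[
f_y=3(1+C_1\ell)\,Z\,\eta_r\,e^{-|x-y|/(C_1\ell r)} .
\]
Then $|h1_B|\le f$ and $e\le f$. By H\"older's inequality,
\[
u_4(f,f,f,f)\le\|u_4\|\sum_yf_y^4\lesssim q:=a_r\ell^{d+4}Z^4 .
\]
If $q$ is not small, the first bound in \eqref{eq:deficit} is trivial, so we assume that $q$ is small. A translation by at most $r$ changes $f$ by a bounded factor. Translation invariance and positivity of $u_{2j}$, followed by Lemma~\ref{lem:known}(d), therefore give
\[
u_{2j}(\delta_x,f,\dots,f)\le\frac{C^j}{\eta_rr^d}\,u_{2j}(f,\dots,f)\le C^j(2j)!\,q^{j/2}\chi_r\eta_r\qquad(j\ge2).
\]
It follows that the Taylor series at $t=0$ of the real analytic function $t\mapsto\Sigma_r(th1_B)(\delta_x,e)$ converges on $[0,1]$. Its first two nonzero terms at $t=1$ are $G_r(\delta_x,e)-\chi_r\eta_rQ_r(x;h)$, and the others sum to $O(q^{3/2}\chi_r\eta_r)$. Thus $D_r(x;h1_B)=Q_r(x;h)+O(q^{3/2}+a_r^{10})$. An application of \eqref{eq:cont} with $h'=h1_B$ completes the proof.
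\end{proof}

\subsection{Localization and linear response}\label{sec:local}

Let $\phi$ have law $\mu$ and let $(\zeta_r)_{r>0}$ be an independent centered Gaussian process with $\E[\zeta_r\otimes\zeta_\rho]=R_{\max(r,\rho)}$. Put $h_r=R_r\phi+\zeta_r$ and let $\cF_r$ be generated by $(h_\rho)_{\rho\ge r}$. The conditional law of $\phi$ given $\cF_r$ is $\mu_{r,h_r}$. From now on $\bar\phi_r,\Sigma_r,Z_r,D_r$ are evaluated at $h_r$, and $\Cov_r$ denotes the conditional covariance. In the time variable $t=-\log r$ the usual filtering equations hold (see, e.g., \cite{Eldan,BBD}):
\begin{equation}\label{eq:filter}
dh=K\bar\phi\,dt+dM,\qquad d\,\E[F\mid\cF_r]=\Cov_r(F,\phi)\cdot dM ,
\end{equation}
where $M$ is a Gaussian martingale with covariance $K\,dt$. By It\^o's formula,
\begin{equation}\label{eq:cov}
d\Cov_r(F,\phi)=-\Sigma K\Cov_r(F,\phi)\,dt+d(\text{martingale}).
\end{equation}
A \emph{linear response} is an adapted solution of $d\theta=K\Sigma\theta\,dt$, started at some scale $r\le\infty$. By \eqref{eq:cov},
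\begin{equation}\label{eq:mart}
\Cov_r(F,\phi)\cdot\theta_r\quad\text{and, in particular,}\quad w_r:=\Sigma_r\theta_r\quad\text{are martingales.}
\end{equation}
We write $\theta^f,w^f$ if $\theta_\infty=f$. Nonnegative initial values give nonnegative responses. Let $U_{\rho,r}$ be the solution operator from scale $r$ to scale $\rho<r$ of the deterministic equation obtained on replacing $\Sigma$ by $G_\rho$. It is a nonnegative kernel, its total mass $\exp\int_\rho^r\alpha s_t\chi_t\,dt/t$ is controlled by Proposition~\ref{prop:flow}(b), and $|\theta_\rho|\le U_{\rho,r}|\theta_r|$ by Lemma~\ref{lem:known}(b).

\begin{lem}[Size of the observed field]\label{lem:field}
Assume the setting of Subsection~\ref{sec:setting}, let $1\le r\le r'\le\xi$ and write $\tilde h_r=h_r/\eta_r$. The variables $\tilde h_r(x)$, $r^{(d-\alpha)/2}\bar\phi_r(x)$ and $\phi_x$ have bounded sub-Gaussian norms. There is a probability kernel $\pi$ with first moment $O(r')$ such that
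\begin{equation}\label{eq:contract}
|\tilde h_r|\le|n|+C(r/r')^{(d-\alpha)/2}\,\pi*|\tilde h_{r'}| ,
\end{equation}
where each $n(x)$ has bounded sub-Gaussian norm conditionally on $\cF_{r'}$. For $q\ge1$ we have $\|Z_r(x)\|_q\lesssim1$ and, with $C$ independent of $q$,
\begin{equation}\label{eq:lyap}
\E[Z_r(x)^q\mid\cF_{r'}]^{1/q}\le C_q+C(r/r')^{(d-\alpha)/2}Z_{r'}(x).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:field}]
By \eqref{eq:filter}, $\bar\phi_\rho(x)$ is a continuous martingale. Its bracket is at most $\int_\rho^\infty\chi_t^2K_t(0)\,dt/t\lesssim\min(\rho,\xi)^{\alpha-d}$ for $\rho\ge1$. This gives the claim for $\bar\phi_r$. The claim for $\phi_x$ follows, because $\phi_x-\bar\phi_1(x)$ is conditionally sub-Gaussian by Lemma~\ref{lem:known}(b). Next,
\[
h_r=h_{r'}+(R_r-R_{r'})\bar\phi_{r'}+\eta_rn,\qquad
\eta_rn=\int_r^{r'}K_\rho(\bar\phi_\rho-\bar\phi_{r'})\frac{d\rho}\rho+M_r-M_{r'} .
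\]
The bracket bound and the smoothness of the heat kernel show that $n(x)$ and $r(n(x)-n(y))/|x-y|$ have bounded conditional sub-Gaussian norms. This also holds for $r'=\infty$, in which case $n=\tilde h_r$. Since $|\bar\phi_{r'}|\le G_{r'}|h_{r'}|$ and $s_r\chi_{r'}\eta_{r'}\asymp(r/r')^{(d-\alpha)/2}\eta_r$, we obtain \eqref{eq:contract}. Chaining on blocks of side $r$ and a union bound over the blocks give the bounds on $Z_r$.
\end{proof}

The deterministic bound $|\theta_\rho|\le U_{\rho,r}|\theta_r|$ loses a factor $1+O(a)$ per scale. The next result shows that in $L^p$ the loss is almost of order $a^2$.

\begin{prop}[Moments of the linear response]\label{prop:response}
Assume the setting of Subsection~\ref{sec:setting}. Let $p\ge4$, $1\le r\le\xi$, and let $\theta$ be a linear response started at scale $r$ with $\chi_r\max_x\|\theta_r(x)\|_{2p}\le1$. For $\rho\le r$ put
\[
b^2=a_r^{2-4/p}+\int_{\max(\rho,1)}^ra_t^{2-4/p}\frac{dt}t .
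\]
Then $\chi_\rho\|\theta_\rho(x)\|_p\lesssim e^{Cb^2}$ for all $x$. If $\rho\ge1$, then also $\|w_\rho(x)-w_r(x)\|_p\lesssim b\,e^{Cb^2}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:response}]
By linearity we may assume that $\theta\ge0$. The total mass of $U_{\rho,1}$ is $O(1/\chi_\rho)$ for $\rho<1$, so we may also assume that $\rho\ge1$. Let $r_j=\max(rL^{-j},\rho)$, with a large constant $L$ to be fixed below, and define
\[
X_j=1+\max_x\|w_{r_j}(x)\|_p,\qquad Y_t=\chi_t\max_{x,y}\|\theta_t(x)Z_t(y)^6\|_p .
\]
Since $w$ is a martingale and $\theta_{r_j}=\theta_r+\int_{r_j}^rK_tw_t\,dt/t$, the sequence $X_j$ is nondecreasing and $\chi_{r_j}\|\theta_{r_j}(x)\|_p\lesssim X_j$.

For $t\in[r_{j+1},r_j]$ we have $\theta_t\le U_{t,r_j}\theta_{r_j}$. The right side is $\cF_{r_j}$-measurable, and $U_{t,r_j}$ has total mass at most $2\chi_{r_j}/\chi_t$ if $g_0,\eps_0$ are small. Conditioning on $\cF_{r_j}$ and using \eqref{eq:lyap} gives
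\[
Y_t\le C_pX_j+C(t/r_j)^{3(d-\alpha)}Y_{r_j}.
\]
Fix $L$ such that $CL^{-3(d-\alpha)}\le1/2$. Since $Y_r\lesssim1$ by the Cauchy-Schwarz inequality, induction gives $Y_t\lesssim X_j$ for $t\in[r_{j+1},r_j]$.

The row of $G_t-\Sigma_t\ge0$ at $x$ has total mass $\chi_tD_t(x)$. By Jensen's inequality,
\[
\big((G_t-\Sigma_t)\theta_t\big)(x)^p\le(\chi_tD_t(x))^{p-1}\sum_yG_t(x-y)\theta_t(y)^p .
\]
With \eqref{eq:deficit} this yields
\[
\big\|\big((G_t-\Sigma_t)\theta_t\big)(x)\big\|_p\lesssim(a_t\ell^C)^{1-1/p}Y_t\lesssim a_{r_j}^{1-2/p}X_j .
\]
Duhamel's formula now shows that $w_{r_{j+1}}(x)$ differs from the $\cF_{r_j}$-measurable variable $(G_{r_{j+1}}U_{r_{j+1},r_j}\theta_{r_j})(x)$ by $O(a_{r_j}^{1-2/p}X_j)$ in $L^p$. The martingale increment $w_{r_{j+1}}(x)-w_{r_j}(x)$ therefore obeys the same bound. By Burkholder's inequality,
\[
\|w_{r_j}(x)-w_r(x)\|_p^2\lesssim\sum_{i<j}a_{r_i}^{2-4/p}X_i^2 .
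\]
As $X_0\lesssim1$, the discrete Gronwall lemma completes the proof.
\end{proof}

The linear response expresses covariances through gradients.

\begin{lem}[Approximate integration by parts]\label{lem:ibp}
Assume the setting of Subsection~\ref{sec:setting}. There is a constant $\rho_0\in(0,1]$ such that for $\rho\le\rho_0$, all $f$ and all $F\in H^1(\mu)$,
\[
\big|\Cov(F,\phi(f))-s_\rho^{-1}\E[\nabla F(\phi)\cdot\theta^f_\rho]\big|\lesssim s_\rho^{-2}N^{d/2}\,\|\nabla F\|_2\max_x\|\theta_\rho^f(x)\|_4 .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:ibp}]
Write $\theta=\theta_\rho^f$. By \eqref{eq:mart}, $\Cov(F,\phi(f))=\E\Cov_\rho(F,\phi(\theta))$. Integration by parts under $\mu_{\rho,h}$ gives
\[
s_\rho\Cov_\rho(F,\phi(\theta))=\E[\nabla F\cdot\theta\mid\cF_\rho]-\Cov_\rho(F,F'),\qquad F'=\theta\cdot\big(\nabla H+(R_\rho-s_\rho)\phi\big).
\]
For small $\rho$ the Hamiltonian of $\mu_{\rho,h}$ has Hessian at least $s_\rho+\nu\ge s_\rho/2$. So the Brascamp-Lieb inequality gives $|\E\Cov_\rho(F,F')|\le2s_\rho^{-1}\|\nabla F\|_2\|\nabla F'\|_2$. Finally $\nabla F'=(A+R_\rho-s_\rho+\nu+3g\phi^2)\theta$, where $\|A+R_\rho-s_\rho\|\lesssim1$ and $\phi_x$ has bounded moments.
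\end{proof}

\subsection{Summary}

The table lists, for large $r$ and $\xi$, the running coupling constant and the two resulting bounds on the normalized response $w^1/\chi$. Here $\delta>0$ is arbitrary.

\begin{center}
\begin{tabular}{|l||c|c|c|}
\hline
& $a_r$ & deterministic bound & $L^2$-bound\\
\hline\hline
$\eps=0$ & $O(1/\log r)$ & $(\log\xi)^C$ & $O(1)$\\
\hline
$\eps>0$ & $\asymp\eps$ & $\xi^{C\eps}(\log\xi)^C$ & $\xi^{O_\delta(\eps^{2-\delta})}$\\
\hline
\end{tabular}
\end{center}

\section{Stochastic partial differential equations (SPDEs)}\label{sec:dynamic}

\subsection{The linearized dynamics}

Let $\cL$ be the generator of \eqref{eq:sde} and $P_t=e^{t\cL}$. In this section $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\mu)$. Define the self-adjoint operators
\[
\cH_ku=-\cL u+(\nu+3g\phi_0^2)\,u+\sum_yA(y)\,e_k(y)\,u\circ S_y .
\]
We say that $F$ has \emph{profile} $\psi$ at momentum $k$ if $\partial_xF=e_k(x)\,\psi\circ S_x$ for all $x$.

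\begin{lem}[Helffer-Sj\"ostrand representation]\label{lem:HS}
The function $P_t\Phi_k$ has profile $e^{-t\cH_k}1$. The semigroup $e^{-t\cH_0}$ preserves positivity, and $\cH_0\ge0$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:HS}]
Let $Y$ be an independent random walk with generator $-A$, started at $0$. The Feynman-Kac formula reads
\begin{equation}\label{eq:FK}
(e^{-t\cH_k}u)(\phi)=\E_\phi\Big[e^{-\int_0^t(\nu+3g\phi_{Y_s}(s)^2)\,ds}\,e_k(Y_t)\,u(S_{Y_t}\phi(t))\Big].
\end{equation}
Differentiating \eqref{eq:sde} with respect to the initial value gives the first claim, and the second is clear from \eqref{eq:FK}. For bounded $u$, positivity gives
\[
\langle u,e^{-t\cH_0}u\rangle\le\|u\|_\infty^2\langle1,e^{-t\cH_0}1\rangle=\|u\|_\infty^2N^{-d}\langle\Phi,-\cL P_t\Phi\rangle\le\|u\|_\infty^2 .
\]
So the spectral measure of every bounded $u$ is carried by $[0,\infty)$.
\end{proof}

Let $\psi_*$ be the profile of $F_*=\chi^{-1}(-\cL)^{-1}\Phi$. By Lemma~\ref{lem:HS} and \eqref{eq:defs},
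\begin{equation}\label{eq:psi}
\psi_*\ge0,\qquad\E\psi_*=1,\qquad\cH_0\psi_*=1/\chi,\qquad\E\psi_*^2=\cT/\chi .
\end{equation}
In particular $\cT\ge\chi$.

\begin{cor}[Upper bound on the autocorrelation time]\label{cor:upper}
Assume the setting of Subsection~\ref{sec:setting} and let $p\ge8$. Then $\cT\lesssim\chi\,\xi^{C_p\eps^{2-4/p}}$. In particular $\cT\asymp\chi$ if $\eps=0$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:upper}]
We have $0\le\theta^1_\xi\le U_{\xi,\infty}1\lesssim1$. Apply Proposition~\ref{prop:response} to a small multiple of $\theta^1/\chi$, with $r=\xi$ and $\rho=\rho_0$. By Proposition~\ref{prop:flow}(a), $b^2\lesssim1+\eps^{2-4/p}\log\xi$. Lemma~\ref{lem:ibp} then gives $|\Cov(F,\Phi)|\lesssim\chi e^{Cb^2}N^{d/2}\|\nabla F\|_2$. Now take $F=F_*$, for which $\Cov(F_*,\Phi)=N^d\cT$ and $\|\nabla F_*\|_2^2=N^d\cT/\chi$.
\end{proof}

\subsection{SPDEs in the critical dimension}\label{sec:critical}

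We regard $X^N_t$ as the distribution on $\R^d/\Z^d$ with Fourier coefficients
\[
\hat X^N_t(n)=N^{-(d+\alpha)/2}\,\Phi_{-2\pi n/N}(N^\alpha t),\qquad n\in\Z^d .
\]

\begin{thm}[Fixed coupling in the critical dimension]\label{thm:critical}
Let $d\in\{1,2,3\}$, $\alpha=d/2$ and $g\in(0,g_0]$. Choose $\nu=\nu_N$ such that $N^\alpha/\chi\ge1$ converges to some $m<\infty$, and put $\sigma_N=\chi/\cT$. Then
\[
0<\liminf_{N\to\infty}\sigma_N\le\limsup_{N\to\infty}\sigma_N<1 .
\]
For all $T>0$ and $\beta<-d/2$, the process $(X^N_{t/\sigma_N})_{t\in[0,T]}$ converges in law in $C([0,T],H^\beta)$ to the stationary solution of \eqref{eq:OU}.
\end{thm}

Such $\nu_N$ exist for every $m\ge1$, since $\chi$ decreases continuously from $\infty$ to $0$ as $\nu$ increases.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Throughout, $k=2\pi n/N$ with fixed $n\in\Z^d$, and constants may depend on $n$ and $m$. Since $a_\xi\to0$, Proposition~\ref{prop:flow}(d) gives
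\begin{equation}\label{eq:static}
N^\alpha/\hat G(k)\to\omega_n:=|2\pi n|^\alpha+m .
\end{equation}
Moreover $\|\cH_k-\cH_0\|\to0$, because the kernel of $A$ on $\Z^d$ is summable. It suffices to argue along subsequences. We may thus assume that the spectral measure of the function $1$ with respect to $\cH_0$ converges on $[0,\infty]$. Let $\sigma$ be the mass of the limit at $0$, so that
\[
\sigma=\lim_{T\to\infty}\lim_{N\to\infty}\langle1,e^{-T\cH_0}1\rangle .
\]
The second moment of this spectral measure is $\E(\nu+3g\phi_0^2)^2$. It is bounded below uniformly in $N$, as one sees by conditioning on the spins other than $\phi_0$. The third moment is the quadratic form of $\cH_0$ at $\nu+3g\phi_0^2$, which is bounded. Hence $\sigma<1$.

\emph{Step 1: tame functions.} Call a sequence of functions $u=u_N$ \emph{tame} if $\|u\|_\infty+\sum_x\Lip_x(u)$ is bounded in $N$. Products and positive parts of tame functions are tame.

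For fixed $T$ the operator $e^{-T\cH_0}$ preserves tameness. Indeed, changing $\phi_z(0)$ by $1$ changes $\phi_y(s)$, for $s\le T$, by at most $C_T\,e^{-TA}(y-z)$, by comparison with the linear equation. The exponential in \eqref{eq:FK} is bounded, and it is Lipschitz in $s\mapsto\phi_{Y_s}(s)$ for the supremum norm. So its Lipschitz constants sum to at most $C_T$ times the number of sites visited by $Y$, and this number has bounded mean.

By Lemma~\ref{lem:field}, $G\le G_r+Cr^{\alpha-d}$ for $1\le r\le\xi$. Hence the average of $G$ over any box of side $l$ tends to $0$ as $N\to\infty$ and then $l\to\infty$. By Lemma~\ref{lem:known}(a), the same is true of the average of $|\Cov(u,u'\circ S_y)|$ over $y$ in such a box, for tame $u,u'$.

\emph{Step 2: a tame kernel for integration by parts.} We claim that for every $\delta>0$ there is a tame real $W$, with $\|W\|_2$ bounded independently of $\delta$, such that for large $N$ and every $F$ with profile $\psi$ at momentum $k$,
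\begin{equation}\label{eq:stein}
\Big|\frac{\langle\Phi_k,F\rangle}{N^d\hat G(k)}-\langle W,\psi\rangle\Big|\le\delta\|\psi\|_2 .
\end{equation}
The same $W$ works for momentum $0$.

Let $f=e_{-k}$. Expanding the linear response in powers of $\Sigma$ and using $0\le\Sigma_t\le G_t$ gives
\[
|G_\xi U_{\xi,\infty}f-w_\xi^f|\le G_\xi U_{\xi,\infty}1-w_\xi^1 .
\]
The right side is $O(\chi)$. Its mean is $O(a_\xi\chi)$, by Proposition~\ref{prop:flow}(b) and $\E w^1=\chi$. So $w^f_\xi/\chi$ is deterministic up to an error that vanishes in every $L^p$. Proposition~\ref{prop:response} with $p=16$ and $a_t\lesssim1/\log t$ now show that
\[
\limsup_{N\to\infty}\max_x\chi^{-1}\|w_r^f(x)-(Gf)(x)\|_{16}\to0\qquad\text{as }r\to\infty .
\]
Recall that $\theta_r^f=f+\int_r^\infty K_tw_t^f\,dt/t$. Hence, for fixed large $r$ and large $N$, we have $\theta_r^f/\hat G(k)=s_r(f+\theta')$ with $\max_x\|\theta'(x)\|_{16}$ as small as we like.

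Let $\theta$ be the linear response with $\theta_r=s_r1$, and let $\rho$ be small. By Proposition~\ref{prop:response} with $p=8$, the part $s_r\theta'$ contributes little to $\theta_\rho^f/(s_\rho\hat G(k))$ in $L^8$, uniformly in $r$ and $\rho$. The part $s_rf$ contributes $f(x)\theta_\rho(x)/s_\rho+o(1)$ as $N\to\infty$, because $U_{\rho,r}$ has bounded first moment for fixed $\rho$ and $r$. Thus Lemma~\ref{lem:ibp} gives \eqref{eq:stein} with
\[
W=s_\rho^{-1}\,\E[\theta_\rho(0)\mid\phi] ,
\]
and Proposition~\ref{prop:response} bounds $\|W\|_2$.

It remains to see that $W$ is tame. It is bounded, since $\theta_\rho\le U_{\rho,r}\theta_r$. By Lemma~\ref{lem:third}, polarization and Proposition~\ref{prop:flow}(c), the third cumulants of $\mu_{t,h}$ decay exponentially in the diameter of the three points, uniformly in $h$, $N$ and $t\in[\rho,r]$. These cumulants are the $h$-derivatives of $\Sigma_t(h)$. Since $h_t=R_t\phi+\zeta_t$ and $\|R_t\|=s_t$, Duhamel's formula bounds $\sum_x\Lip_x(W)$.

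\emph{Step 3: the zero energy state is unique.} Pass to a further subsequence along which the spectral measures of $W$ and $W+1$ also converge. Put $c_W=\lim_T\lim_N\langle W,e^{-T\cH_0}1\rangle$. Apply \eqref{eq:stein} to $F=P_T\Phi$, for which the first term lies in $[1-T/\chi,1]$. This gives $|c_W-1|\le\delta$. As $c_W\le\|W\|_2\sqrt\sigma$, we find that $\sigma>0$.

Let $u=W-c_W/\sigma$ and $u_T=e^{-T\cH_0}u$. We claim that
\begin{equation}\label{eq:unique}
\lim_{T\to\infty}\lim_{N\to\infty}\|u_T\|_2=0 .
\end{equation}
Let $\mathcal Q\ge0$ be the quadratic form of $\cH_0$. For real $v$ with positive and negative parts $v^\pm$,
\[
\mathcal Q(v)=\mathcal Q(v^+)+\mathcal Q(v^-)+2\sum_{y\ne0}|A(y)|\,\langle v^+,v^-\circ S_y\rangle .
\]
For each fixed $y\neq0$, $|A(y)|$ is bounded below uniformly in $N$. Also $\mathcal Q(u_{T'})\le\|u\|_2^2/T'$. Hence $\limsup_N\langle u_{T'}^+,u_{T'}^-\circ S_y\rangle\to0$ as $T'\to\infty$. By the spectral theorem, $\sup_{T'\ge T}\lim_N\|u_T-u_{T'}\|_2\to0$ as $T\to\infty$. Therefore
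\[
\sup_{y\ne0}\,\limsup_{N\to\infty}\,\langle u_T^+,u_T^-\circ S_y\rangle\to0\qquad\text{as }T\to\infty .
\]
For fixed $T$ the functions $u_T^\pm$ are tame. Averaging over $y$ in a large box and using Step 1, we get $\lim_T\limsup_N\E u_T^+\,\E u_T^-=0$. By the choice of $u$ we also have $\lim_T\lim_N\E u_T=0$. Hence $\lim_T\limsup_N\|u_T\|_1=0$. Now \eqref{eq:unique} follows from $\|u_T\|_2^2\le\|u\|_\infty\|u_{2T}\|_1$.

\emph{Step 4: the spectrum of a Fourier mode.} Let $F$ have profile $\psi$ at momentum $k$, with $\|\psi\|_2$ bounded and $\|\cH_k\psi\|_2\to0$. Then $\langle u,\psi\rangle=\langle u_T,\psi\rangle+o(1)$ for every $T$, so $\langle u,\psi\rangle\to0$ by \eqref{eq:unique}. Since $\delta$ in \eqref{eq:stein} is arbitrary and $\sigma$ does not depend on it,
\begin{equation}\label{eq:BG}
\frac{\langle\Phi_k,F\rangle}{N^d\hat G(k)}-\frac{\langle1,\psi\rangle}\sigma\to0 .
\end{equation}
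By \eqref{eq:psi} and Corollary~\ref{cor:upper} this applies to $F_*$. It shows that $\sigma_N\to\sigma$, which proves the first assertion of the theorem.

It also applies to $F=t(t-N^\alpha\cL)^{-1}\Phi_k$ for $t>0$. Let $\mathfrak p_N$ be the normalized spectral measure of $\Phi_k$ with respect to $-N^\alpha\cL$, and let $I=\int t/(t+x)\,\mathfrak p_N(dx)$. The first term in \eqref{eq:BG} equals $I$. By \eqref{eq:static},
\[
\langle1,\psi\rangle=N^{-d}\langle\Phi_k,-\cL F\rangle=\frac t{\omega_n}(1-I)+o(1).
\]
Hence $I\to t/(t+\sigma\omega_n)$ for all $t>0$. This means that $\mathfrak p_N$ converges to the point mass at $\sigma\omega_n$.

\emph{Step 5: convergence of the process.} Let $F_n=2\sigma\omega_n(\sigma\omega_n-N^\alpha\cL)^{-1}\Phi_{-k}$, with profile $\psi_n$. By Step 4, both $F_n-\Phi_{-k}$ and $N^\alpha\cL F_n+\sigma\omega_n\Phi_{-k}$ are $o(N^{(d+\alpha)/2})$ in $L^2$. So It\^o's formula for $F_n$ gives
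\begin{equation}\label{eq:approx}
\hat X^N_t(n)=\hat X^N_0(n)-\sigma\omega_n\int_0^t\hat X^N_s(n)\,ds+\sqrt2\,M^n_t+o(1)\quad\text{in }L^2 ,
\end{equation}
with the continuous martingales
\[
M^n_t=N^{-(d+\alpha)/2}\sum_x\int_0^{N^\alpha t}e_{-k}(x)\,\psi_n(S_x\phi(s))\,dB_x(s).
\]
Step 4 also gives $\|\psi_n\|_2^2\to\sigma$ and $\langle1,\psi_n\rangle\to\sigma$. Since $\|\cH_0\psi_n\|_2\to0$, it follows that
\[
\lim_{T\to\infty}\lim_{N\to\infty}\|\psi_n-e^{-T\cH_0}1\|_2^2=\sigma-2\sigma+\sigma=0 .
\]
The function $(e^{-T\cH_0}1)^2$ is tame. By Step 1, the bracket of $M^n$ and $\overline{M^{n'}}$ at time $t$ therefore converges in $L^1$ to $\sigma t\,1_{n=n'}$. The martingale central limit theorem shows that the $M^n$ converge jointly to the Fourier modes of $\sqrt\sigma$ times a cylindrical Wiener process.

Now solve \eqref{eq:approx} from a time $-S$, use $\E|\hat X^N_{-S}(n)|^2\le1$, and let $S\to\infty$. This shows that the finite-dimensional distributions of $X^N_t$ converge to those of $V_{\sigma t}$. Finally, by reversibility an increment of $\hat X^N(n)$ is half the sum of a forward and a backward martingale increment \cite{LZ}. Hence $\E|\hat X^N_t(n)-\hat X^N_s(n)|^4\lesssim|t-s|^2$ uniformly in $n$ and $N$. This gives tightness in $C([0,T],H^\beta)$ for $\beta<-d/2$. As $\sigma_N\to\sigma>0$, the proof is complete.
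\end{proof}

\subsection{SPDEs below the critical dimension}\label{sec:WF}

\begin{thm}[Anomalous dynamic exponent]\label{thm:WF}
Let $d\in\{1,2,3\}$ and $\delta\in(0,1)$. There is $\eps_\delta>0$ with the following property. For all $\eps\in(0,\eps_\delta]$ and $g\in(0,g_0]$ there are constants $c,C>0$, depending on $d,\delta,\eps,g$, such that for $\alpha=(d+\eps)/2$ and all $N,\nu$ with $1\le\xi\le N$,
\[
c\,\xi^{\alpha+\eps^{2+\delta}}\le\cT\le C\,\xi^{\alpha+\eps^{2-\delta}} .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:WF}]
The upper bound is Corollary~\ref{cor:upper} with $4/p<\delta$. For the lower bound we show that the probability density $\psi_*$ from \eqref{eq:psi} gains a definite amount of entropy on every scale. We only use scales $r\in[r_0,\xi/2]$, on which $a_r\asymp\eps$, and we write $\ell=\log(1/\eps)$. Put
\[
\bar\chi_r=\E(\Sigma_r1)(0),\qquad\chi_r^{\rm lin}=\frac\chi{1+s_r\chi},\qquad
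x_r=\frac{\big(R_r(\Sigma_r1-\bar\chi_r)\big)(0)}{s_r\chi_r}.
\]
The variable $x_r$ is centered and $|x_r|\le1$. By \eqref{eq:deficit} and Lemma~\ref{lem:field}, $\E x_r^2\lesssim\eps^2\ell^C$ and $\bar\chi_r\asymp\chi_r$.

\emph{Step 1: $\chi_r^{\rm lin}-\bar\chi_r\gtrsim\eps^2\chi_r$.} Take $F=\Phi$ in \eqref{eq:cov} and use translation invariance. This gives the identity
\begin{equation}\label{eq:mmse}
\frac1{\bar\chi_r}-\frac1{\chi_r^{\rm lin}}=\int_r^\infty\alpha s_\rho\,\frac{\chi_\rho^2}{\bar\chi_\rho^2}\,\Var\big((e^{\rho^2\Delta/2}D_\rho)(0)\big)\frac{d\rho}\rho .
\end{equation}
Let $\rho\in[r,2r]$. By \eqref{eq:deficit}, the random variable in \eqref{eq:mmse} equals $q(h_\rho,h_\rho)$ up to an error $O(\eps^{3/2}\ell^C)$ in $L^2$. Here $q$ is the quadratic form $(e^{\rho^2\Delta/2}Q_\rho)(0)$, which has nonnegative coefficients. Given $\phi$, the field $h_\rho$ is Gaussian with covariance $R=R_\rho$. Hence, for every $v\ne0$,
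\[
\Var q(h_\rho,h_\rho)\ge2\operatorname{Tr}(qRqR)\ge2\Big(\frac{q(Rv,Rv)}{v\cdot Rv}\Big)^2 .
\]
Let $v$ be the indicator function of the ball of radius $C_2\rho$ around $0$, with $C_2$ a large constant. Then $v\cdot Rv\lesssim s_\rho\rho^d$, and $Rv\gtrsim s_\rho$ on the ball of half that radius. By Proposition~\ref{prop:flow}(c), a fixed fraction of the mass of $u_4$ lies on configurations of diameter at most $C_2\rho/4$. So $q(Rv,Rv)\gtrsim s_\rho^2\|u_4\|/\chi_\rho$, and the ratio in the last display is $\gtrsim a_\rho\asymp\eps$. Thus the variance in \eqref{eq:mmse} is $\gtrsim\eps^2$ for $\rho\in[r,2r]$, and the claim follows.

\emph{Step 2: $\E[\psi_*x_r]\gtrsim\eps^2$.} For $\Theta\in H^1(\mu)$ we have $\E[\nabla F_*\cdot\nabla\Theta]=\E[\Phi\Theta]/\chi$. Apply this, for fixed $\zeta$, to
\[
\Theta=\sum_y\big(\bar\phi_r(y)-\chi_r^{\rm lin}h_r(y)\big),\qquad\nabla\Theta=R_r(\Sigma_r1-\chi_r^{\rm lin}),
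\]
and then average over $\zeta$. By the law of total variance,
\[
N^{-d}\,\E[\Phi\Theta]=\chi-\bar\chi_r-\chi_r^{\rm lin}s_r\chi=\chi_r^{\rm lin}-\bar\chi_r\ge0 .
\]
Translation invariance now gives $\E[\psi_*\,(R_r\Sigma_r1)(0)]\ge s_r\chi_r^{\rm lin}$. Hence $\E[\psi_*x_r]\ge(\chi_r^{\rm lin}-\bar\chi_r)/\chi_r$, and Step 1 applies.

\emph{Step 3: distant scales decouple.} Let $L=\eps^{-110}$, $r'=Lr\le\xi$ and $b\in(0,1]$. Solve \eqref{eq:filter} from the scale $r'$ with two initial values $h,h'$ and the same $M$. By Lemma~\ref{lem:known}(b), the two solutions differ at scale $r$ by at most $U_{r,r'}|h-h'|$. By Proposition~\ref{prop:flow}(b), the total mass of $(\eta_{r'}/\eta_r)\,U_{r,r'}$ is
\[
O\big(L^{-(d-\alpha)/2+C\eps}\big)=O(L^{-1/5})=O(\eps^{22}).
\]
Take $h=h_{r'}$ and let $h'$ be an independent copy of it. Use \eqref{eq:cont} together with $\ell^C\sqrt t\lesssim\eps^{10}+\eps^{-11}t$. This gives, for some probability vector $\pi_1$,
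\[
\E[e^{2bx_r}\mid\cF_{r'}]\le\E e^{2bx_r}+C\eps^{10}+C\eps^{11}\pi_1\cdot|\tilde h_{r'}|,\qquad
\E e^{2bx_r}\le1+Cb^2\eps^2\ell^C .
\]
By \eqref{eq:contract}, for every probability vector $\pi$ there is another one, $\pi_2$, such that
\[
\E\big[e^{2\eps^{10}\pi\cdot|\tilde h_r|}\mid\cF_{r'}\big]\le\exp\big(C\eps^{10}+C\eps^{11}\pi_2\cdot|\tilde h_{r'}|\big).
\]
By the Cauchy-Schwarz inequality, for small $\eps$ there is thus a probability vector $\pi'$ with
\begin{equation}\label{eq:step}
\E\big[e^{bx_r+\eps^{10}\pi\cdot|\tilde h_r|}\mid\cF_{r'}\big]\le\exp\big(Cb^2\eps^2\ell^C+C\eps^{10}+\eps^{10}\pi'\cdot|\tilde h_{r'}|\big).
\end{equation}

\emph{Step 4: conclusion.} Since $\cT\ge\chi$, we may assume that $\xi\ge Lr_0$. Let $J$ be the largest integer with $\xi L^{-J}\ge r_0$, and put $X=b\sum_{j=1}^Jx_{\xi L^{-j}}$. Iterating \eqref{eq:step} from the finest scale to the coarsest, and using Lemma~\ref{lem:field} at the scale $\xi$, we get
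\[
\log\E e^X\le CJ\big(b^2\eps^2\ell^C+\eps^{10}\big)+C .
\]
Jensen's inequality, the entropy inequality and Step 2 give
\[
\log\frac\cT\chi=\log\E\psi_*^2\ge\E[\psi_*\log\psi_*]\ge\E[\psi_*X]-\log\E e^X\ge J\big(cb\eps^2-Cb^2\eps^2\ell^C-C\eps^{10}\big)-C .
\]
Choose $b$ to be a small multiple of $\ell^{-C}$. Since $J\ge\log(\xi/r_0)/(110\,\ell)-1$, we obtain $\cT\ge c(g,\eps)\,\chi\,\xi^{c\eps^2\ell^{-C}}$. For small $\eps$ the last exponent exceeds $\eps^{2+\delta}$. This completes the proof of Theorem~\ref{thm:WF}.
\end{proof}

\begin{remark}[Spectral gap]
The inverse spectral gap of \eqref{eq:sde} is at least $\cT$, so it is anomalous as well. An upper bound follows as in \cite{BBD}. By \eqref{eq:filter} and Lemma~\ref{lem:known}(b), the mean conditional variance of any $F$ decays at rate at most $\alpha s_r\chi_r$ in the time $t=-\log r$. Proposition~\ref{prop:flow} and the Brascamp-Lieb inequality at the scale $\rho_0$ then bound the inverse gap by $C\xi^{\alpha+C\eps}(1+\log\xi)^C$.
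\end{remark}

\end{document}
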